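\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\CZ}{CZ}

\title[Minimal periods in dimension four]{Minimal periods of star-shaped superquadratic Hamiltonian systems in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Rabinowitz's minimal period conjecture in $\R^4$ without convexity. Suppose that a superquadratic function $H\in C^2(\R^4,\R)$ has positive radial derivative and that its non-constant periodic solutions have positive mean index. We prove that every $T>0$ is then the minimal period of a solution. Multiple covers are excluded by the embeddedness of holomorphic lines instead of by index iteration.
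\end{abstract}

\maketitle

\section{Introduction and main result}

Write $J_0$ for the standard symplectic matrix on $\R^{2n}$. Given $H\in C^2(\R^{2n},\R)$ and $T>0$, we look for solutions of
\begin{equation}\label{HS}
\dot x(t)=J_0H'(x(t)),\qquad x(t+T)=x(t),
\end{equation}
which have no smaller period.

In 1978 Rabinowitz \cite{Ra} found a non-constant solution of \eqref{HS} for every $T$, when $H$ is non-negative and superquadratic at zero and at infinity. He conjectured that $T$ can be made the minimal period. After work of Ambrosetti and Mancini \cite{AM}, Ekeland and Hofer \cite{EH} proved this for strictly convex $H$. Dong and Long \cite{DL}, and Liu and Long \cite{LL}, relaxed convexity by means of iteration inequalities for the Maslov-type index. For second order systems Long \cite{Lo} obtained a minimal period of at least $T/(n+1)$. For convex reversible systems Liu \cite{Li} found a brake orbit of minimal period $T$ or $T/2$. Zhang \cite{Zha} treated semipositive Hamiltonians, and Zhou \cite{Zho} reached the minimal period $T$ under partial convexity assumptions.

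The index method for first order systems compares an upper bound for the index of a minimax solution with a lower bound for the index of its prime orbit. Some form of convexity supplies the lower bound. In dimension four we show that the sign of the mean index is enough.

\begin{theorem}\label{main}
Suppose that $H\in C^2(\R^4,\R)$ satisfies:
\begin{itemize}
\item[(H1)] there are $\mu>2$ and $r_0>0$ with $0<\mu H(x)\le H'(x)\cdot x$ for $|x|\ge r_0$;
\item[(H2)] $H(x)=o(|x|^2)$ as $x\to0$;
\item[(H3)] $H'(x)\cdot x>0$ for $x\ne0$;
\item[(H4)] every non-constant periodic solution has positive mean index.
\end{itemize}
Then for every $T>0$ the problem \eqref{HS} has a solution with minimal period $T$. This solution can be chosen with mean index in $[2,4]$ and with self-linking number $-1$ in its energy level.
\end{theorem}

Condition (H4) lets the mean indices be arbitrarily small. For example, the function $|z_1|^4+|z_2|^4-2\kappa|z_1|^2|z_2|^2$ satisfies (H1)--(H4) for $0<\kappa<1$, and its orbits on the axes have mean index $2(1-\kappa)$. For $\kappa$ near $1$, high iterates of these orbits have the index of a mountain pass solution, so an index estimate alone cannot decide minimality. Condition (H4) holds whenever the two smallest eigenvalues of $H''$ have positive sum (Corollary \ref{cor}).

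Conditions (H3) and (H4) are additional to those of Rabinowitz, so the theorem does not settle his conjecture in $\R^4$ in full. Nor do we claim that the solution is a brake orbit when $H$ is reversible.

Theorem \ref{main} follows from a more general result on families of contact forms, Theorem \ref{general}. We insert into $\C P^2$ a long neck along which the energy level varies slowly, in either direction, and we slice the holomorphic line through two fixed points. Brouwer's theorem lets the slices themselves steer the energy, so that their action minus $T$ times the energy increases. This quantity is bounded, so the motion has to stop. Since the line is embedded, we can arrange that it stops only at a simple orbit of period $T$.

Holomorphic spheres were used to find solutions of given period by Hofer and Viterbo \cite{HV}. Stretching Gromov's lines along one star-shaped level, and the winding count in Proposition \ref{sturm}, are due to Hofer, Wysocki and Zehnder \cite{HWZ2,HWZ}. The control of multiple covers through embeddedness comes from Hutchings \cite{Hu} and Siefring \cite{Si}; see also Cioba and Wendl \cite{CW}. A slow limit relating the fixed period and fixed energy problems appears in Bourgeois and Oancea \cite{BO}. The standard results that we quote are collected in the appendix.

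\section{Winding inequalities}

Identify $\R^4$ with $\C^2$. Let $\alpha_0=\frac12\langle J_0x,dx\rangle|_{S^3}$ and $\xi=\ker\alpha_0$. All winding numbers refer to a trivialization of $\xi$ over $S^3$.

Let $\alpha=f\alpha_0$ with $f>0$. A closed Reeb orbit is written $\gamma=z^k$ with $z$ simple. Its action is $A(\gamma)=\int_\gamma\alpha$. The rotation number of the linearized flow on $\xi$, counted in full turns, is $\theta(\gamma)=k\theta(z)$. It depends continuously on the orbit and on $f\in C^2$. If $\gamma$ is non-degenerate, its Conley--Zehnder index is
\[
\CZ(\gamma)=\lfloor\theta(\gamma)\rfloor+\lceil\theta(\gamma)\rceil .
\]

The self-linking number $\slk$ of a transverse knot is odd. Let the knot $K$ be a closed braid with $k$ strands in a thin tube around a transverse knot $z$, given as the graph of $\rho:\R/k\Z\to\C$. Then
\begin{equation}\label{writhe}
\slk(K)=k^2\slk(z)+\sum_{j=1}^{k-1}w_j,
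\end{equation}
where $w_j$ is the winding number of $\rho(t+j)-\rho(t)$ over $\R/k\Z$.

\begin{lemma}\label{closed}
Let $f_\nu\to f$ in $C^2$, and let simple orbits $\gamma_\nu$ of $f_\nu\alpha_0$ converge to $z^k$ with $k\ge2$. Then $w=\theta(z^k)$ is an integer, which is odd if $k=2$. If $\slk(\gamma_\nu)=-1$, then $w\notin\{1,2\}$.
\end{lemma}

\begin{proof}
The difference of two strands of $\gamma_\nu$ solves a linear equation whose coefficients tend to those of the linearized flow along $z$. After normalization it subconverges to a non-zero $k$-periodic solution of the linearized equation, which is antiperiodic if $k=2$. Hence all $w_j$ equal $w$ for large $\nu$, and $w$ is odd if $k=2$. If $\slk(\gamma_\nu)=-1$ and $w\in\{1,2\}$, then \eqref{writhe} gives $k^2\slk(z)=-1-(k-1)w$. This is impossible, as the right side lies strictly between $-k^2$ and $0$.
\end{proof}

\begin{lemma}\label{knot}
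Let $K$ arise from a transverse knot $z$ by successive cablings with closed torus braids. If $K$ is slice and $\slk(K)=-1$, then $z$ and all intermediate knots have self-linking number $-1$.
\end{lemma}

\begin{proof}
The signature function $\sigma_K$ vanishes almost everywhere. Let $K$ be the $(p,q)$-cable of $K'$, with $p\ge2$. By \eqref{lith}, $\sigma_{T(p,q)}$ is invariant almost everywhere under rotation by $2\pi/p$. If $|q|\ge2$, it jumps exactly at the points $e^{2\pi im/pq}$ with $m$ divisible by neither $p$ nor $q$. This set is not invariant, because the rotation replaces $m$ by $m+q$ and some $1+lq$ is divisible by $p$. Thus $q=\pm1$, and $\sigma_{K'}$ vanishes almost everywhere.

By \eqref{writhe}, $-1=p\slk(K')+(p-1)q$. As $\slk(K')$ is odd, $q=1$ and $\slk(K')=-1$. Now repeat the argument with $K'$.
\end{proof}

For the rest of this section $f$ is smooth, and $\alpha$ has finitely many closed orbits in the range of actions considered. They may be degenerate. Let $a$ be the height coordinate on $\R\times S^3$. Let $J$ send $\partial_a$ to the Reeb field and restrict to a compatible complex structure $j$ on $\xi$. Along the cylinder over $\gamma$, the linearized Cauchy--Riemann equation is
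\begin{equation}\label{lin}
\delta_s+i\delta_t+S(t)\delta=0,
\end{equation}
with $S$ symmetric. Its solutions $e^{\lambda s}e(t)$ are called \emph{modes}; see \S\ref{modes}.

\begin{lemma}\label{asym}
Let $\delta\not\equiv0$ be a bounded solution of $\delta_s+i\delta_t+B(s,t)\delta=0$ for $s\ge0$. Assume that as $s\to\infty$ the translates of $B$ subconverge in $C^\infty_{loc}$ to $S$, up to a shift in $t$. Then for large $s$ the loop $\delta(s,\cdot)$ has no zeros and has winding number $w\le\theta(\gamma)$. The normalized translates of $\delta$ subconverge to non-zero sums of modes with winding number $w$. On $s\le0$ the same holds with $w\ge\theta(\gamma)$.
\end{lemma}

\begin{proof}
Solve $g_s+ig_t=-(B\delta)/\delta$. The right side is bounded. Integrating its mean value in $s$, and convolving the rest with the exponentially decaying Green kernel, we obtain a solution with $|g(s+s',t)-g(s,0)|\le C(1+|s'|)$. The function $e^{-g}\delta$ is holomorphic and grows at most exponentially, so it is meromorphic at the puncture. Hence $\delta$ has no zeros for large $s$, and
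\[
|\delta(s+s',t)|\le Ce^{C|s'|}|\delta(s,t')|
\]
whenever $s$ and $s+s'$ are large.

The normalized translates therefore subconverge to nowhere vanishing solutions of \eqref{lin} with winding number $w$ and at most exponential growth. Such a solution is a finite sum of modes. The extreme modes dominate at the two ends, so all its modes have winding number $w$. If $w>\theta(\gamma)$, these modes have $\lambda\ge\lambda_0>0$. Then $\|\delta(s+1,\cdot)\|_{L^2}\ge e^{\lambda_0/2}\|\delta(s,\cdot)\|_{L^2}$ for all large $s$, contrary to boundedness. The negative end is symmetric.
\end{proof}

We apply the lemma to three objects on an end of a finite energy curve:
\begin{itemize}
\item the normal component of $\partial_a$;
\item the end itself, written as a graph over the orbit cylinder;
\item one sheet of the end, written as a graph over another.
\end{itemize}
The first solves the normal linearized equation, because translations preserve $J$. For the other two, use conformal coordinates on the base and complex normal coordinates. Then $J$ is standard along the zero section. So the equation for a holomorphic graph has the form $\delta_s+i\delta_t+B\delta=0$, with $B$ depending smoothly on $\delta$ and $d\delta$. In each case the coefficients converge as required, since the end converges to the orbit cylinder.

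A curve is \emph{trivial} if it covers an orbit cylinder, possibly with branch points.

\begin{proposition}\label{sturm}
Let $u$ be a non-trivial finite energy sphere with one positive end $\gamma_+$, and let all its negative ends have $\theta>0$. Then there is an integer $w\ge1$ such that $\theta(\gamma_-)\le w\le\theta(\gamma_+)$ for every negative end $\gamma_-$.
\end{proposition}

\begin{proof}
Take the domain to be $\C\setminus P$, with the positive puncture at $\infty$. Let $\pi$ be the projection to $\xi$ along $\partial_a$ and the Reeb field. On each end, $\pi u_s$ has the same winding number as the normal component of $\partial_a$. Call it $w$ at $\infty$ and $w_p$ at $p\in P$. By Lemma \ref{asym}, $w\le\theta(\gamma_+)$ and $w_p\ge\theta(\gamma_p)>0$. The zeros of $\pi\circ du$ count positively \cite{HWZ2}, and their number is $(w-1)-\sum_p(w_p-1)$. Hence $w\ge1$ and $w\ge w_p$ for all $p$.
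\end{proof}

The next theorem takes the place of an iteration inequality.

\begin{theorem}\label{cover}
Let $u$ be as in Proposition \ref{sturm}. Alternatively, let $u$ be a finite energy plane in a completed filling of $(S^3,\alpha)$ whose underlying somewhere injective plane has a non-degenerate limit with $\theta\ge1$. Assume that $\theta(\gamma_+)<3$. Assume also that the slices of $u$ at almost all large heights are $C^1$-limits of slice transverse knots with self-linking number $-1$.

Then the covering degree $d$ of $u$ is $1$ or $2$, and $\gamma_+=z^d$ with $z$ simple, $\slk(z)=-1$ and $\theta(z)\ge1$.
\end{theorem}

\begin{proof}
Let $u'$ be the underlying somewhere injective curve and $z^k$ its positive end. In both cases $\theta(z^k)\ge1$, so $d\le2$. By Lemma \ref{asym}, a high slice $K'$ of $u'$ is an embedded closed braid around $z$ with all $w_j\le2$.

We claim that $K'$ is an iterated cable of $z$. If $z^k$ is non-degenerate, this follows from \cite{Si}. Otherwise $u'$ is as in Proposition \ref{sturm}. Write its end as a graph $\rho$, and let $\rho_\infty$ be a limit of normalized translates, with winding number $w'\le2$. If $\partial_s\rho_\infty\not\equiv0$, then $w'$ is the winding number of $\pi u'_s$. If $\partial_s\rho_\infty\equiv0$, then $w'=\theta(z^k)$. So $w'\in\{1,2\}$.

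The eigenfunctions with winding number $w'$ span a plane, whose non-zero elements vanish nowhere. The deck group $\Z_k$ acts linearly on this plane, so $\rho_\infty(0,\cdot)$ lies on an invariant ellipse. This ellipse sweeps out a torus around $z$. Thus the graph of $\rho_\infty(0,\cdot)$ covers a cable of $z$, with a degree dividing $w'$. Hence $K'$ is this cable or a closed braid with two strands around it. The claim follows.

The approximating slice knots are copies of $K'$ if $d=1$, and $(2,q)$-cables of $K'$ if $d=2$. Lemma \ref{knot} gives $\slk(K')=\slk(z)=-1$. Now \eqref{writhe} yields $k^2-1\le2(k-1)$, so $k=1$.
\end{proof}

\section{Holomorphic lines in slowly varying necks}

Let $I=[E_-,E_+]\subset(0,\infty)$. Let $f>0$ be a smooth function on $I\times S^3$ with $\partial_Ef>0$, and put $\alpha_E=f_E\alpha_0$. Fix $c>\max f$, $A_*=2\pi c$ and $\bar A\ge A_*+10$.

A \emph{state} of level $E$ is a closed orbit $\gamma$ of $\alpha_E$ with $A(\gamma)\le\bar A$. We identify it with $(E,m)$, where $m$ is the measure that $\alpha_0$ induces on $\gamma$, counted with multiplicity. Then $A(\gamma)=m(f_E)$, and we put
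\[
\tau(\gamma)=m(\partial_Ef_E).
\]
The states form a compact subset $\cO$ of $I\times\mathcal M$. Here $\mathcal M$ is the space of finite positive measures on $S^3$, with a metric for the weak topology. In this section we assume:

\begin{itemize}
\item[(G)] $\theta>0$ on $\cO$. Each level has finitely many states. They are all non-degenerate, except on finitely many interior levels.
\end{itemize}

\subsection{Necks and caps}
Let $F>0$ be a function on $\R\times S^3$, and let $j_a$ be compatible complex structures on $\xi$. Put $\alpha=F\alpha_0$. Define $J$ by $J|_\xi=j_a$ and by letting $J\partial_a$ be the Reeb field of $F(a,\cdot)\alpha_0$. Then $\alpha=-da\circ J$. If $K+\partial_a\log F>0$, the form $d(e^{Ka}\alpha)$ tames $J$. So the height satisfies the maximum principle on holomorphic curves. We assemble $J$ from three pieces.

The \emph{neck} is $[0,N]\times S^3$. It is given by $E_0,\dots,E_N\in I$ with $|E_{i+1}-E_i|\le\eps$. Fix a smooth non-decreasing function $\psi$ on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. On $[i,i+1]$ put
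\[
E(a)=E_i+\psi(a-i)(E_{i+1}-E_i),\qquad F=f_{E(a)},\qquad j_a=j .
\]

The \emph{lower cap} lies in $a\le0$. It joins the standard structure with $F=1$ to the data $(f_{E_-},j)$.

An \emph{upper cap} of level $E$ starts with the data $(f_E,j)$, and $F$ is non-decreasing in $a$ on it. After some length, $F=c$ and $j_a$ is standard. Over one more unit of height, $F$ rises to $2c$ as a function of $a$ alone, and then stays constant.

We allow small perturbations of $J$ in a fixed shell of each cap. In the upper cap this shell lies in the last unit, where $\partial_aF>0$. The perturbations preserve tameness and the maximum principle. They also preserve the inequality $d\alpha\ge0$ on complex tangent lines in the upper cap.

The two standard ends are compactified by a point $0$ and by a line $\ell_\infty$. The result is $\C P^2$, with a taming form $d(\phi(a)\alpha)$ diffeomorphic to a Fubini--Study form. Fix $p\in\ell_\infty$. By \emph{the line} we mean the unique $J$-line through $0$ and $p$. A \emph{cap curve} is a finite energy sphere in an upper cap, completed by a negative cylindrical end, which meets $\ell_\infty$ exactly once, transversally at $p$.

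We choose the lower cap generic. By \S\ref{trans}, every somewhere injective plane through $0$ in its completion that ends at a state has $\CZ\ge3$.

\subsection{The main loop}
Parametrize the line by $\C\cup\{\infty\}$, sending $0$ to $0$ and $\infty$ to $p$. For a regular value $a$ of the height, let $D(a)$ be the component of $\{\text{height}\le a\}$ containing $0$. By the maximum principle it is a disc. Its boundary $\Gamma(a)$ is the \emph{main loop}. For $a$ in the neck, $\Gamma(a)$ is a transverse knot that bounds an embedded holomorphic disc in a ball. Therefore
\begin{equation}\label{slice}
\Gamma(a)\ \text{is slice and}\ \slk(\Gamma(a))=-1 .
\end{equation}
Put $A(a)=\int_{\Gamma(a)}\alpha$. Define $x_i=(E_i,m_i)\in I\times\mathcal M$ by
\[
m_i(h)=\int_i^{i+1}\psi'(a-i)\int_{\Gamma(a)}h\,\alpha_0\;da .
\]
At a regular value, the main loop varies continuously with $J$. So $x_i$ is continuous in $J$, by Sard's theorem and dominated convergence.

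We may also replace the lower cap by a cylindrical end, and the line by a punctured sphere that meets $\ell_\infty$ as a cap curve does. We then mark one negative puncture as $0$. Everything in this subsection applies to such curves, except \eqref{slice} and the statements about the lower cap.

\begin{lemma}\label{action}
The function $A$ has bounded variation on the neck, $A(N)\le A_*$, and
\[
dA\ \ge\ E'(a)\Big(\int_{\Gamma(a)}\partial_Ef_{E(a)}\,\alpha_0\Big)\,da .
\]
\end{lemma}

\begin{proof}
The function $e^{Ka}A(a)=\int_{D(a)}d(e^{Ka}\alpha)$ is increasing. We extend it to the critical values by right continuity. The singular part of $dA$ is thus non-negative. On an interval of regular values, apply Stokes' theorem to the annulus swept out by $\Gamma(a)$. Here $d\alpha=d_{S^3}\alpha+E'\partial_Ef\,da\wedge\alpha_0$, and the first term is non-negative on the curve. Finally, $d\alpha\ge0$ on the curve in the upper cap, and its action at $\ell_\infty$ is $A_*$.
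\end{proof}

Now take a sequence of such curves with $\eps\to0$, $N\to\infty$ and $\sum|E_{i+1}-E_i|\le L$. Assume that the upper caps vary in a compact family and that $A\le\bar A-1$ on the necks. We suppress the sequence index.

\begin{lemma}\label{local}
Let $i\to\infty$ and $N-i\to\infty$. Along a subsequence, $E_i\to E$ and the curves shifted down by $i$ converge to a finite energy sphere in the symplectization of $\alpha_E$. It has one positive end $\gamma_+$ and a marked negative end $\gamma_-$. At almost all heights its main loops are the limits of the main loops. For $i=N$ the limit is a cap curve. For $i=0$ it is a plane through $0$ in the completed lower cap.
\end{lemma}

\begin{proof}
Apply Stokes' theorem and Gronwall's inequality from the top downwards. This bounds the total action of each slice, and the total $d_{S^3}\alpha$-energy, in terms of $L$. Lemma \ref{action}, applied upwards, bounds $A$ away from zero on the neck.

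Rescale the domain so that a main loop at height about $i$ passes through $1\in\C$. By \S\ref{ends}, the gradients are locally bounded outside a finite set $P\ni0$. The chosen loop surrounds $0$, so it meets every small circle about $1$. Hence the shifted heights are locally bounded on $\C\setminus P$, and a subsequence converges there to a finite energy map. By the maximum principle, the points of $P$ are negative or removable punctures.

The point $0$ is not removable. Otherwise a small circle about it would have arbitrarily small action and would enclose the main loop of some fixed lower height. Stokes' theorem for $e^{Ka}\alpha$ would then contradict the lower bound for $A$. So the limit is non-constant, and $\infty$ is its positive puncture.

At almost every height, the main loop of the limit is a regular level circle avoiding $P$. The nearby level circles of the approximating curves surround $0$, and by the maximum principle they are the main loops.

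The same argument applies at the caps. For $i=0$, the negative punctures are filled in by the point $0$. For $i=N$, the limit meets $\ell_\infty$ and so uses up the whole action $A_*$ there. No area is left for a bubble at $\infty$. Hence the limit meets $\ell_\infty$ transversally at $p$.
\end{proof}

If $A(\gamma_+)=A(\gamma_-)$, the limit is an unbranched trivial cylinder. Otherwise $A(\gamma_+)>A(\gamma_-)$, and we call $\gamma_-\to\gamma_+$ a \emph{jump}. A jump along a trivial curve raises the multiplicity of the orbit; we call it a \emph{merger}. By Proposition \ref{sturm}, no jump decreases $\theta$.

\begin{lemma}\label{chain}
Let $\delta>0$. Along a subsequence there are consecutive intervals $[p_l,q_l]$, $0\le l\le r$, called stretches, and states $y_l,y_l'$ with the following properties.
\begin{enumerate}
\item The limits of Lemma \ref{local} at $p_l$ and $q_l$ are the cylinders over $y_l$ and $y_l'$.
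\item On a stretch, $x_i$ is within $\delta$ of $\cO$ and of $x_{i+1}$.
\item Only $o(1/\eps)$ indices lie outside the stretches.
\item Each $y_l'\to y_{l+1}$ is a jump, and $y_r'$ is an end of a cap curve. For lines, $y_0$ is the end of the limit plane at $i=0$.
\end{enumerate}
One may also start at any $p_0$ at which the limit is an unbranched trivial cylinder.
\end{lemma}

\begin{proof}
Subtract from $A$ a primitive of the right side in Lemma \ref{action}. The result $G$ is non-decreasing and uniformly bounded. We claim that there are $R,\kappa>0$ such that $G(i+R)-G(i-R)\ge\kappa$ for every $i\in[R,N-R]$ that violates (2), far enough along the sequence. Otherwise some sequence of such indices would have an unbranched trivial cylinder as its limit. Then $x_i$ and $x_{i+1}$ would converge to the same state, a contradiction.

So the number of indices violating (2) is bounded. Add $0$ and $N$ to them, and pass to a subsequence along which they form groups of bounded diameter whose mutual distances tend to infinity. Apply Lemma \ref{local} to each group. Then remove neighbourhoods of the groups whose radii tend to infinity sufficiently slowly.
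\end{proof}

\begin{lemma}\label{caps}
Let $\Lambda\subset I$ be a finite set of non-degenerate levels. There is a continuous family of upper caps, indexed by $E\in I$, such that no cap curve has an end with $\theta>2$. For $E\in\Lambda$, none has an end with $\theta=2$ either.
\end{lemma}

\begin{proof}
On a non-degenerate level, a cap curve has index $2-\sum(\CZ(\gamma)-1)$, where the sum runs over its ends. Every term is non-negative, since $\theta>0$. So all ends have $\CZ\le3$ for a generic cap, and $\CZ\le4$ in a generic one-parameter family.

Let $e$ be a degenerate level. Choose $\eta>0$ such that no state of level $e$ has $\theta\in(2,2+\eta]$. Choose a non-degenerate level $e'>e$ so close to $e$ that $\theta\ne2+\eta$ on all states with level near $[e,e']$. Consider the cap of level $e$ which consists of a neck rising uniformly from $e$ to $e'$, followed by a fixed generic cap of level $e'$.

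This cap has the required property once its neck is long enough. Otherwise we obtain a sequence of cap curves with a marked end satisfying $\theta>2+\eta$. Apply Lemma \ref{chain}, starting far down this end. For small $\delta$ no stretch crosses the value $\theta=2+\eta$, and no jump decreases $\theta$. So the generic cap of level $e'$ has a curve with an end satisfying $\theta>2$, a contradiction.

Choose such caps, all of one length, on the degenerate levels. Choose generic caps of this length on $\Lambda$. Extend them to a family by interpolation; the condition that $F$ be non-decreasing is convex. Finally, perturb the family generically over the remaining levels.
\end{proof}

\section{Applications to nonlinear Hamiltonian systems}

\begin{theorem}\label{general}
Let $T>0$, and let $f\in C^2(I\times S^3)$ satisfy $f>0$ and $\partial_Ef>0$. Fix $c>\max f$, and put $A_*=2\pi c$ and $\bar A=2(A_*+TE_+)+10$. Assume:
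\begin{itemize}
\item[(F1)] $\tau>T$ for all states of level $E_-$;
\item[(F2)] $\tau<T$ for all states of level $E_+$ with $A\le A_*+TE_++3$;
\item[(F3)] $\theta>0$ for all states.
\end{itemize}
Then there is a simple state $z$ with $\tau(z)=T$, $\slk(z)=-1$ and $1\le\theta(z)\le2$.
\end{theorem}

\begin{proof}
Suppose that there is no such state. We reach a contradiction in five steps.

\smallskip\noindent
\emph{Step 1. Reduction to a generic family.}
By compactness of $\cO$ and Lemma \ref{closed}, both (F1)--(F3) and our supposition survive $C^2$-small perturbations of $f$. By \S\ref{generic} we may assume that $f$ is smooth, that (G) holds, and that every simple state with multiplier $1$ is a fold. We may also assume that distinct folds have distinct levels, and that the action of a fold differs from $\bar A$, from $\bar A/2$, and from the actions of the other simple states on its level.

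Put
\begin{align*}
\cP&=\{z^k\in\cO:\ k\le2,\ \slk(z)=-1,\ \theta(z)\ge1,\ \theta(z^k)\le5/2\},\\
\cL&=\cP\cap\{\theta\le2\}.
\end{align*}
Both sets are compact by Lemma \ref{closed}. For $z^k\in\cL$ we have $\tau(z)\ne T$. The double orbits in $\cL$ have $\theta(z)=1$, so by Lemma \ref{closed} no simple orbits accumulate on them. Hence near $\cL$ the set $\cO$ is a curve, parametrized by $E$ except at folds and their doubles.

The set $\cL$ is open in $\cO$, except at those folds and doubled folds whose elliptic branch leaves $\cL$. Call such a point \emph{upper} if $\theta(z^k)>2$ on that branch, and \emph{lower} if $\theta(z)<1$ there.

\smallskip\noindent
\emph{Step 2. A Lyapunov function and a velocity.}
Let $x$ be an upper or lower point, of level $E_x$. Choose $\sigma=\pm1$ so that its two branches lie over $t=\sigma(E-E_x)\ge0$. For small $\rho>0$, let $N_x$ consist of the hyperbolic branch for $t\le3\rho$ and the elliptic branch for $t\le\rho$. Put $\cT=\cL\cup\bigcup_xN_x$. We take $\rho$ so small that $\theta(z)\ge5/6$, $\theta(z^k)<5/2$ and $\tau(z)\ne T$ on $\cT$. We also require that the level ranges belonging to different simple folds be disjoint and contain neither $E_\pm$ nor another degenerate level.

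For $z^k\in\cT$ of level $E$, define
\[
W=A(z)-TE+\beta(k-1)+b(E),\qquad v=\tau(z)-T+b'(E).
\]
Here $b=0$ outside the sets $N_x$. On $N_x$, $b$ is a smooth function of $E$ which vanishes for $t\ge2\rho$. We choose it as follows.
\begin{itemize}
\item For $t\le\rho$, the sign of $v$ is $\sigma$ if $x$ is upper and $-\sigma$ if $x$ is lower.
\item On the hyperbolic branch, $v$ has at most one zero, and it changes sign there.
\item A lower fold and its double have the same function $b$.
\end{itemize}
For this, take $b'$ to be a large constant for $t\le\rho$ and interpolate $v$ over $[\rho,2\rho]$. Then $b'$ is bounded independently of $\rho$, so $b=O(\rho)$.

Choose $\hbar\in(0,1)$ smaller than every action. Make it so small that, near a fold level, the actions on the two branches differ by at least $\hbar$ from those of the other simple states. Put $\beta=\hbar/4$, and take $\rho$ so small that $|b|\le\beta/4$.

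A zero of $v$ is a \emph{sink} if it belongs to an upper point, and a \emph{source} if it belongs to a lower point. The end $t=\rho$ of the elliptic branch of an upper point is a \emph{terminal point}. These three kinds of states are the \emph{rest points}. Let $\cZ$ be the union of the sinks, the closure of $\cP\setminus\cT$, and the set $\{\theta\ge5/2\}$. It is compact and meets $\cT$ only in sinks and terminal points. Apart from the sinks, its states have $\theta>2$.

Choose a continuous function $\varphi:I\times\mathcal M\to[-1,1]$ with these properties.
\begin{itemize}
\item On $\cT$, it vanishes at the rest points and has the sign of $v$ elsewhere.
\item It vanishes on a neighbourhood of $\cZ\setminus\cT$.
\item Near a rest point of level $e$, it depends only on $E$. Its modulus is $\sqrt{|E-e|}$ on each side occupied by $\cT$, and it is zero beyond a terminal point.
\end{itemize}
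Fix small neighbourhoods of the rest points, each cut out by an interval of levels, on which the last property holds. The equation $\dot E=\varphi$ takes time less than $1$ to go between such a rest point and the boundary of its neighbourhood in $\cT$. There is $\eta>0$ with $\varphi v\ge2\eta$ on $\cT$ outside these neighbourhoods.

Put $\Phi(E,m)=\chi(m(f_E))\,\varphi(E,m)$. Here $\chi$ is a continuous cut-off with values in $[0,1]$, equal to $1$ below $\bar A-4$ and to $0$ above $\bar A-3$.

Let $\Lambda$ be the set of levels of sinks and sources. Choose $j$ generic for the forms $\alpha_E$ with $E\in\Lambda$. Then choose a generic lower cap, and upper caps as in Lemma \ref{caps}.

\smallskip\noindent
\emph{Step 3. Jumps of lines.}
We prove three facts about jumps that arise from lines.
\begin{enumerate}
\item[(a)] A jump from $\cT$ ends in $\cT\cup\cZ$. It ends at a source only if it starts at one.
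\item[(b)] A jump from $\cZ$, or from a state of $\cT$ with $\theta>2$, ends in $\cZ$.
\item[(c)] A jump within $\cT$ does not decrease $W$. If it starts in the neighbourhood of a sink, or ends in that of a source, it increases $W$ by at least $\beta/2$.
\end{enumerate}

Write the jump as $\gamma_-=z_-^{k_-}\to\gamma_+=z_+^{k_+}$. Suppose first that its curve is non-trivial and $\theta(\gamma_+)<5/2$. By \eqref{slice} and Theorem \ref{cover}, $\gamma_+\in\cP$ and the curve has covering degree $k_+$. The underlying curve thus has the positive end $z_+$ and a negative end covering $z_-$. So
\begin{equation}\label{prim}
A(z_+)>A(z_-).
\end{equation}
On a level in $\Lambda$ the underlying curve has index at least $1$, and all its negative ends have $\CZ\ge1$. By \S\ref{trans}, on such a level
\begin{equation}\label{strict}
\CZ(z_+)>\CZ(z_-),\qquad\text{and}\quad \CZ(\gamma_+)>\CZ(\gamma_-)\ \text{ if }k_+=1 .
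\end{equation}

For (a), a non-trivial jump ends in $\cP\cup\{\theta\ge5/2\}\subset\cT\cup\cZ$. The same is true of a merger, except when it doubles an elliptic orbit near a lower fold, and then it ends in $\cT$. On the level of a source, all states of $\cT$ have $\CZ(z)\ge2$, with equality at the source. So by \eqref{strict} only a merger can end at a source, and this merger starts at the simple source.

For (b), if $\theta(\gamma_-)>2$, a non-trivial jump has $\theta(\gamma_+)\ge3$ by Proposition \ref{sturm}. A merger from any of the states in (b) has $\theta(\gamma_+)\ge5/2$. A sink has $\CZ(\gamma_-)=4$ and $\CZ(z_-)\ge2$. So \eqref{strict} shows that a non-trivial jump from a sink has $\theta(\gamma_+)>2$. On the level of a sink, $\cT$ contains no state with $\theta>2$. Hence $\gamma_+\in\cZ$.

For (c) we distinguish three cases.
\begin{itemize}
\item If $k_-=1$ and $k_+=2$, then $A(z_+)\ge A(z_-)$. So $W$ gains at least $\beta-2\max|b|\ge\beta/2$.
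\item If $k_-=2$ and $k_+=1$, then $A(z_+)>2A(z_-)$. So $W$ gains at least $\hbar-\beta-2\max|b|\ge\beta/2$.
\item If $k_-=k_+$, then \eqref{prim} holds. When both states lie in the same $N_x$, or in none, they have the same value of $b$, and $W$ increases. Otherwise $A(z_+)-A(z_-)\ge\hbar$, and $W$ gains at least $\beta/2$. Near a sink or a source, $N_x$ has only one state on each level, so the second alternative applies.
\end{itemize}

\smallskip\noindent
\emph{Step 4. A line that steers its own neck.}
Put $C_0=A_*+TE_++3$ and fix
\begin{equation}\label{L}
L>C_0/\eta+4C_0/\beta+1 .
\end{equation}
Let $N=\lfloor L/\eps\rfloor$. For $s\in[-1,1]^N$, put $E_0=E_-$, and let $E_{i+1}$ be the point of $I$ nearest to $E_i+\eps s_i$. Attach the lower cap and the upper cap of level $E_N$ to this neck, and take the line. The map $s\mapsto(\Phi(x_i))_{0\le i<N}$ is continuous. By Brouwer's theorem it has a fixed point. For this fixed point,
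\begin{equation}\label{feedback}
E_{i+1}=E_i+\eps\Phi(x_i),\quad\text{truncated at the ends of }I .
\end{equation}

For small $\eps$ we have $A\le\bar A-1$ on the neck. Indeed, suppose that $A(i)\ge\bar A-2$. Lemma \ref{action} gives $m_i(f_{E_i})\ge\bar A-3$. Then $E_{i+1}=E_i$ and $A(i+1)\ge A(i)$. By induction $A(N)\ge\bar A-2>A_*$, which is false.

Let $\eps\to0$, and apply Lemma \ref{chain} with $\delta$ small, depending on all previous choices. By Theorem \ref{cover} and the choice of the lower cap, $y_0\in\cT\cup\cZ$.

We claim that none of the states $y_l,y_l'$ lies in $\cZ$. Suppose that one of them, $y$, does, and let $e$ be its level. Apply Lemma \ref{chain} again from that place. Take the new $\delta$ small compared with the distances between the finitely many states of level $e$, and with the neighbourhoods used to define $\varphi$. Near $y$ the velocity $\Phi$ vanishes or points towards $e$. So $E_i=e+o(1)$ as long as $x_i$ is near $y$. The first stretch therefore stays near $y$ and ends at $y$. By (b), the next jump ends in $\cZ$, on the same level. Repeating this, we find that a state of $\cZ$ is an end of a cap curve. This contradicts Lemma \ref{caps} and proves the claim.

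\smallskip\noindent
\emph{Step 5. The time spent near $\cT$ is bounded.}
The set $\cT$ is open in $\cO$, except at the ends of the added elliptic arcs. At such an end, $\Phi$ vanishes or points into $\cT$. So a stretch that starts in $\cT$ stays near $\cT$ and ends in $\cT$. A stretch cannot enter the neighbourhood of a source from outside, and inside it moves away from the source. The state $y_0$ has level $E_-$, so it is not near a source. By (a) and Step 4, all $y_l,y_l'$ lie in $\cT$, and none is a rest point.

Near $\cT$, the multiplicity $k$ and the function $b$ are well defined. Extend $v$ by $v(E,m)=m(\partial_Ef_E)/k-T+b'(E)$. Along a stretch put
\[
W_i=A(i)/k-TE_i+\beta(k-1)+b(E_i).
\]
At the two ends of the stretch, $W_i$ converges to $W(y_l)$ and $W(y_l')$. Lemma \ref{action} gives
\begin{equation}\label{gain}
W_{i+1}-W_i\ge v(x_i)(E_{i+1}-E_i)-O(\eps^2).
\end{equation}
For small $\delta$ we have $\varphi v\ge-1/(2L)$ along all stretches, and $\varphi v\ge\eta$ outside the neighbourhoods of rest points.

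By \eqref{feedback}, \eqref{gain} and (c), the total decrease of $W$ is at most $1/2+o(1)$. The last state has action at most $A_*$. Hence $W_i\le A_*+1$ throughout, and the nearby states satisfy
\[
A(z)\le A_*+TE_++2 .
\]
It follows that $\chi=1$ along the stretches. By (F1) and (F2), $\varphi$ points into $I$ whenever a stretch is near an end of $I$. So there is no truncation in \eqref{feedback}, and $E_{i+1}-E_i=\eps\varphi(x_i)$ on every stretch.

Count each index as time $\eps$. In the limit, the stretches have total duration $L$. Since $W(y_0)\ge-TE_+-1$, the total increase of $W$ is at most $C_0$. Therefore the time spent outside the neighbourhoods of rest points is at most $C_0/\eta$. Also, at most $2C_0/\beta$ jumps gain $\beta/2$ or more.

It remains to count the visits to these neighbourhoods.
\begin{itemize}
\item A visit near a source begins a stretch and lasts at most time $1$. By (c), the preceding jump gains at least $\beta/2$.
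\item A visit near a sink ends a stretch. It lasts at most time $1$, since otherwise the stretch would end at the sink. Unless the stretch is the last one, the following jump gains at least $\beta/2$.
\item A visit near a terminal point also ends a stretch and lasts at most time $1$. By (b), that stretch is the last one.
\end{itemize}
Altogether $L\le C_0/\eta+4C_0/\beta+1$. This contradicts \eqref{L}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (H1)--(H3), the equation $H(\sqrt{f_E(x)}\,x)=E$ defines a $C^2$ function $f$ on $(0,\infty)\times S^3$. Radial projection identifies $\alpha_E$ with the restriction of $\frac12\langle J_0x,dx\rangle$ to $H^{-1}(E)$. This form takes the value $\frac12H'(x)\cdot x$ on the Hamiltonian vector field. Differentiating the defining equation shows that $\partial_E\log f$ is the reciprocal of this value. So $\partial_Ef>0$, and $\tau(\gamma)$ is the time in which the Hamiltonian flow traverses $\gamma$.

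The linearized Hamiltonian flow preserves the vector field and the tangent space of the level. On their quotient it induces the linearized Reeb flow. Hence the mean index of $\gamma$ is $2\theta(\gamma)$, and (H4) gives (F3).

By (H2), $H''(0)=0$. For small $E_-$, the level $H^{-1}(E_-)$ lies in a ball on which $\|H''\|<2\pi/T$. By Yorke's estimate \cite{Yo}, all its periods exceed $T$. This is (F1).

By (H1), for large $E_+$ we can take $A_*=O(E_+^{2/\mu})$, and $\tau\le2A/(\mu E_+)$ on the level $E_+$. Choose $E_+$ so large that $A_*+3<(\mu/2-1)TE_+$. Then (F2) holds. The simple orbit given by Theorem \ref{general} is the required solution.
\end{proof}

The following pointwise condition is the strict form of Lagrangian plurisubharmonicity in the sense of Harvey and Lawson \cite{HL}.

\begin{corollary}\label{cor}
Let $H\in C^2(\R^4,\R)$ satisfy \textup{(H1)--(H3)}. Assume that for $x\ne0$ the trace of $H''(x)$ on every Lagrangian plane is positive. This holds, for instance, if the two smallest eigenvalues of $H''(x)$ have positive sum. Then every $T>0$ is the minimal period of a solution of \eqref{HS}.
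\end{corollary}

\begin{proof}
Transport a Lagrangian plane by the linearized flow along a non-constant periodic solution. The argument of its squared determinant grows at twice the trace of $H''$ on the plane. This rate has a positive lower bound along the solution, so the mean index is positive. Thus (H4) holds.
\end{proof}

\section{Appendix. Standard results used above}

\subsection{Modes}\label{modes}
By \cite[\S3]{HWZ2}, the eigenfunctions $e$ in the modes of \eqref{lin} vanish nowhere. Their winding number is non-decreasing in $\lambda$, and each integer occurs with total multiplicity two. A non-zero combination of eigenfunctions with winding number $w$ vanishes nowhere and has winding number $w$.

The function $e$ solves $\dot e=i(S+\lambda)e$. The rotation number of this equation is non-decreasing in $\lambda$ and equals $\theta(\gamma)$ at $\lambda=0$. Hence $w>\theta(\gamma)$ implies $\lambda>0$, and $w<\theta(\gamma)$ implies $\lambda<0$.

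\subsection{Ends and bubbling}\label{ends}
The following facts from \cite{Ho,HWZ} need no non-degeneracy. At a non-removable puncture of a finite energy curve, every sequence of translates subconverges smoothly to an orbit cylinder of a fixed action. If there are finitely many orbits of this action, the orbit is the same for all sequences.

For a sequence of curves with bounded energy, rescaling at a point where the gradients blow up produces a non-constant finite energy plane. In a symplectization, its $d\alpha$-area is at least the smallest action. If it meets the compact part of a cap, the monotonicity lemma gives it a definite area there. So after passing to a subsequence there are only finitely many such points.

\subsection{Lines}
For a tame almost complex structure on $\C P^2$, two distinct points lie on a unique holomorphic sphere of degree one. This sphere is embedded and depends continuously on the structure. Two distinct such spheres meet once, transversally \cite{Gr,MS}.

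\subsection{Transversality}\label{trans}
Somewhere injective curves with non-degenerate ends are regular for generic data, and also in generic families \cite{Dr,We}. Thus the index is at least $0$ for a curve that crosses the perturbed shell of a generic cap, and at least $-1$ in a generic one-parameter family. It is at least $1$ for a non-trivial curve in a symplectization with generic $j$. With our trivialization, the indices are
\[
\CZ(\gamma_+)-3,\qquad 2-\sum(\CZ(\gamma_-)-1),\qquad \CZ(\gamma_+)-1-\sum(\CZ(\gamma_-)-1).
\]
These hold, in order, for planes through $0$, for cap curves, and for spheres with one positive end in a symplectization.

\subsection{Knots}
By the relative adjunction formula \cite{Hu}, the transverse boundary of an embedded holomorphic disc in the ball has self-linking number $-1$. The signature function of a slice knot vanishes almost everywhere \cite{Tr}. For the $(p,q)$-cable $K$ of $K'$, Litherland's formula \cite{Lit} states that
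\begin{equation}\label{lith}
\sigma_K(\omega)=\sigma_{T(p,q)}(\omega)+\sigma_{K'}(\omega^p)
\end{equation}
almost everywhere on the unit circle. The function $\sigma_{T(p,q)}$ jumps exactly at the roots of the Alexander polynomial of the torus knot, which are simple.

\subsection{Generic Hamiltonians}\label{generic}
The closed orbits of a generic smooth Hamiltonian with two degrees of freedom undergo only the generic bifurcations of Meyer \cite{Me,Ta}. Fix a compact range of regular levels and a bound on the period. Then each level has finitely many closed orbits, and only finitely many orbits in all are degenerate. A simple orbit with multiplier $1$ is a \emph{fold}: one elliptic and one hyperbolic branch issue from it, both on the same side of its level. The further requirements of Step 1 in \S4 exclude finitely many equalities between levels or actions. They are achieved by small perturbations near the orbits involved.

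\end{document}
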